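# Lipschitz functions for the weak trace class and other principal operator ideals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the functions $f$ that satisfy $\|f(A)-f(B)\|_{S_{1,\infty}}\le C\|A-B\|_{S_{1,\infty}}$ for self-adjoint operators. The condition is $\sum_n\rho_n(f)/n<\infty$, where $\rho_n(f)$ is the error of best rational approximation in the Lipschitz seminorm. More generally, for each Lipschitz function $f$ we find, up to constants, the largest possible $n$th singular value of $f(A)-f(B)$ when $A-B$ ranges over a principal ideal with a regular generator. This characterizes the Lipschitz functions of all such ideals, including the weak Schatten classes $S_{p,\infty}$ with $0<p\le1$.

## 1. Introduction and main results

Let $H$ be a separable infinite-dimensional Hilbert space, and let $\mathcal I$ be a quasi-normed ideal of operators on $H$. A continuous function $f:\mathbb R\to\mathbb R$ is called *$\mathcal I$-Lipschitz* if
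$$
\|f(A)-f(B)\|_{\mathcal I}\le C\|A-B\|_{\mathcal I}\tag{1.1}
$$
for all bounded self-adjoint $A,B$ with $A-B\in\mathcal I$. Such a function is Lipschitz in the ordinary sense. Deciding which Lipschitz functions satisfy (1.1) is a basic problem of perturbation theory that goes back to M. G. Krein; see the survey [2].

For the trace class $S_1$ the Lipschitz condition is not enough, and Peller [9] showed that membership in the Besov class $B^1_{\infty,1}$ suffices. Potapov and Sukochev [11] proved that every Lipschitz function is $S_p$-Lipschitz for $1<p<\infty$. By interpolation, the same holds for the weak Schatten classes $S_{p,\infty}$ in that range. At the endpoint, Nazarov and Peller [7] showed that $f(A)-f(B)\in S_{1,\infty}$ when $A-B$ has rank one. Caspers, Potapov, Sukochev and Zanin [4] extended this to $A-B\in S_1$, and bounds for general ideals in terms of the Calderón operator appear in [12]. The estimates of [4, 7, 11, 12] depend on $f$ only through its Lipschitz constant.

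The weak trace class $S_{1,\infty}$, which carries the singular traces of noncommutative geometry, is not normable, and much less is known for ideals of this kind. McDonald and Sukochev [5] found a sufficient Besov condition for $S_p$, $0<p<1$, and showed that no nonconstant periodic function is $S_p$-Lipschitz. McDonald, Sukochev and Zanin [6] studied (1.1) in general quasi-Banach ideals in connection with submajorisation. To our knowledge, no function-theoretic condition was known to be necessary and sufficient for $\mathcal I=S_{1,\infty}$. We give one, as a consequence of a two-sided singular value estimate for each individual function $f$.

Our lower bounds adapt the scheme that Ai and Yang [1] devised for differences of composition operators. In that scheme nearby points are tested by derivative kernels on separated sets, and distant points by edges carrying a difference of two kernels. Errors are absorbed inside finite matrices, so no summability is assumed in advance. The model for the appearance of rational approximation is the theory of Hankel operators due to Peller, Semmes and Pekarskii; see [10, Chapter 6] and [8].

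We now fix notation. For a bounded operator $T$, let $s_n(T)$ be its distance from the operators of rank less than $n$. A positive nonincreasing sequence $w$ is *regular* if there are $0<\alpha\le\beta$ and $0<\kappa\le1$ with
$$
\kappa j^{-\beta}\le w_{jk}/w_k\le\kappa^{-1}j^{-\alpha},\qquad j,k\ge1.\tag{1.2}
$$
The principal ideal $\mathcal I_w$ consists of the operators with $\|T\|_w=\sup_ns_n(T)/w_n<\infty$. The choice $w_n=n^{-1/p}$ gives $S_{p,\infty}$. Put
$$
\Omega_n(f,w)=\sup\frac{s_n(f(A)-f(B))}{\|A-B\|_w},
$$
where $A\ne B$ are bounded and self-adjoint with $A-B\in\mathcal I_w$.

The degree of a rational function $P/Q$ in lowest terms is $\max(\deg P,\deg Q)$. For a real Lipschitz function $f$ and $n\ge1$, define
$$
\rho_n(f)=\inf\{\|f-r\|_{\rm Lip}: r\text{ real rational},\ \deg r<n\},\qquad\sigma_n=\frac{\rho_n(f)}n.
$$
Thus $\rho_1(f)=\|f\|_{\rm Lip}$. For bounded nonnegative sequences $u$ and $w$, let $u\otimes w$ be the nonincreasing rearrangement of the products $u_mw_k$. That is, $(u\otimes w)_n>t$ exactly when at least $n$ of these products exceed $t$. The letter $C$ stands for a constant whose value may vary, and $\lesssim$ and $\asymp$ denote one-sided and two-sided bounds up to such constants.

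The first theorem solves the problem for the weak Schatten classes.

**Theorem 1.1.** *Let $0<p\le1$ and let $f:\mathbb R\to\mathbb R$ be Lipschitz. Then $f$ is $S_{p,\infty}$-Lipschitz if and only if $(\sigma_n)\in\ell^p$. More precisely, for $w_k=k^{-1/p}$ and all $n\ge1$,*
$$
n^{1/p}\,\Omega_n(f,w)\asymp\Big(\sum_{m\le n}\sigma_m^p\Big)^{1/p},\tag{1.3}
$$
*with constants depending only on $p$. In particular, $f$ is $S_{1,\infty}$-Lipschitz if and only if $\sum_n\rho_n(f)/n<\infty$.*

It is a special case of the second theorem.

**Theorem 1.2.** *Let $w$ be regular and let $f:\mathbb R\to\mathbb R$ be Lipschitz. Then*
$$
\Omega_n(f,w)\asymp(\sigma\otimes w)_n,\qquad n\ge1,
$$
*with constants depending only on $\alpha,\beta,\kappa$. Hence $f$ is $\mathcal I_w$-Lipschitz if and only if $\sup_n(\sigma\otimes w)_n/w_n<\infty$, and this supremum is comparable to the best constant in (1.1).*

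Complex functions are covered by taking real and imaginary parts. The theorem does not treat the operator norm or non-principal ideals such as $S_p$.

Section 2 passes to Loewner matrices and sets up the tests. Section 3 reconstructs a rational function from local pieces. Section 4 proves the necessary estimates, first for nearby points and then for distant ones. Section 5 proves the upper bound and both theorems. It ends with a compactly supported $S_1$-Lipschitz function that is not $S_{1,\infty}$-Lipschitz.

## 2. Loewner kernels and local tests

From now on $f$ is real, Lipschitz and nonconstant. We write $N(t;T)$ for the number of singular values of $T$ exceeding $t$, and use the same notation for sequences. Recall that
$$
N(t+t';T+T')\le N(t;T)+N(t';T'),\qquad N(t;T)\le t^{-q}\|T\|_{S_q}^q.
$$
The first inequality in (1.2) gives, for every $u$ and every integer $j\ge1$,
$$
N(\kappa j^{-\beta}t;u\otimes w)\ge jN(t;u\otimes w),\qquad(u\otimes w)_{jn}\ge\kappa j^{-\beta}(u\otimes w)_n.\tag{2.1}
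$$

### 2.1. Loewner matrices

The rows and columns of our finite matrices carry real labels $x_i$ and $y_j$, with $x_i\ne y_j$ for all $i,j$. Labels may repeat. For a kernel $\Gamma(x,y)$, put $\Gamma\circ X=(\Gamma(x_i,y_j)X_{ij})$. We say that $\Gamma$ has rank at most $k$ if it is a sum of $k$ products of a function of $x$ and a function of $y$. In that case $\operatorname{rank}(\Gamma\circ X)\le k\operatorname{rank}X$.

Define
$$
L_f(x,y)=\frac{f(x)-f(y)}{x-y},\qquad\omega_n(f,w)=\sup_{\|X\|_w\le1}s_n(L_f\circ X),
$$
where the supremum also runs over all sizes and labels. Let $a_n(f)$ be the corresponding supremum over rank-one matrices of norm at most one. The Hilbert–Schmidt bound and $1\times1$ matrices show that $a_1(f)=\|f\|_{\rm Lip}$.

If $r=P/Q$ has no real poles, then $Q(x)Q(y)L_r(x,y)$ is a polynomial of degree less than $\deg r$ in $x$. So $L_r$ has rank at most $\deg r$. For real Lipschitz $r$ this gives
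$$
a_{n+\deg r}(f-r)\le a_n(f).\tag{2.2}
$$

The following reduction is standard; compare [5, Section 2] and [6, Theorem A.1].

**Lemma 2.1.** *For regular $w$, we have $\Omega_n(f,w)\le\omega_n(f,w)\le2^\beta\kappa^{-1}\Omega_n(f,w)$.*

*Proof.* Let $A,B$ be Hermitian matrices with disjoint spectra. Index the rows by an eigenbasis of $A$ and the columns by an eigenbasis of $B$. Then $f(A)-f(B)=L_f\circ(A-B)$, so
$$
s_n(f(A)-f(B))\le\omega_n\|A-B\|_w.
$$
By continuity this holds for all Hermitian matrices. For bounded operators, compress to finite-dimensional subspaces increasing to $H$. Compression does not increase $\|A-B\|_w$, the functions of the compressions converge strongly, and $s_n$ is lower semicontinuous under strong convergence. This proves the first inequality.

Conversely, given $X$, put $W=(x-y)^{-1}\circ X$ and
$$
A=\operatorname{diag}(x_i)\oplus\operatorname{diag}(y_j),\qquad E=\begin{pmatrix}0&W\\W^*&0\end{pmatrix},\qquad B=e^{i\varepsilon E}Ae^{-i\varepsilon E}.
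$$
As $\varepsilon\to0$, the matrices $(A-B)/\varepsilon$ and $(f(A)-f(B))/\varepsilon$ tend to $i[A,E]$ and $i[f(A),E]$. The nonzero singular values of these limits are those of $X$ and of $L_f\circ X$, each repeated twice. By (1.2), $\|[A,E]\|_w\le2^\beta\kappa^{-1}\|X\|_w$. ∎

The theorem of Potapov and Sukochev [11] states that $\|f(A)-f(B)\|_{S_q}\le C_q\|f\|_{\rm Lip}\|A-B\|_{S_q}$ for $1<q<\infty$. The same limit turns it into
$$
\|L_f\circ X\|_{S_q}\le C_q\|f\|_{\rm Lip}\|X\|_{S_q}.\tag{2.3}
$$

### 2.2. Kernel estimates

Let $\mathbb H$ be the upper half-plane, let $h(z)=\operatorname{Im}z$, and let $d$ be the distance for the metric $|dz|/h(z)$. With $d=d(z,\zeta)$,
$$
|z-\zeta|^2=4h(z)h(\zeta)\sinh^2\tfrac d2,\qquad|z-\bar\zeta|^2=4h(z)h(\zeta)\cosh^2\tfrac d2.\tag{2.4}
$$
A $1$-separated set has at most $Ce^R$ points in a hyperbolic disk of radius $R$.

Let $P_z$ be the Poisson kernel and $G$ the Poisson extension of $f'$. We associate with $f$ a holomorphic function $F$ on $\mathbb H$ with $\operatorname{Re}F'=G$. Since $G$ is bounded,
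$$
|F^{(k)}|\le C_k\|f\|_{\rm Lip}\,h^{1-k},\qquad k\ge2.\tag{2.5}
$$
For $u,v\in L^1(\mathbb R)$, put $\mathcal B(u,v)=\iint L_f(x,y)u(x)v(y)\,dx\,dy$. For $m\ge1$, put
$$
c_m=h^{2m}|F^{(2m+1)}|,\qquad\Lambda_m(z,\zeta)=h(z)^mh(\zeta)^m\,\partial_z^m\partial_\zeta^mL_F(z,\zeta).
$$

**Lemma 2.2.** *For $z,\zeta\in\mathbb H$,*
$$
\mathcal B(P_z,P_\zeta)=\int_0^1G(sz+(1-s)\zeta)\,ds=\operatorname{Re}L_F(z,\zeta).\tag{2.6}
$$
*The functions $u_z=h(z)^m\partial_z^mP_z$ satisfy $\|u_z\|_1\le C_m$ and $\mathcal B(u_z,u_\zeta)=\frac12\Lambda_m(z,\zeta)$. Moreover $|\Lambda_m(z,z)|\asymp_mc_m(z)$.*

*Proof.* We have $L_f(x,y)=\int_0^1f'(sx+(1-s)y)\,ds$. If $x,y$ are independent Cauchy variables with densities $P_z,P_\zeta$, then $sx+(1-s)y$ has density $P_{sz+(1-s)\zeta}$. This gives (2.6). The remaining assertions follow by differentiation, since $\partial_z^mP_z(x)=\frac{m!}{2\pi i}(x-z)^{-m-1}$ and
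$$
\partial_z^m\partial_\zeta^mL_F(z,\zeta)=\int_0^1s^m(1-s)^mF^{(2m+1)}(sz+(1-s)\zeta)\,ds.\tag{2.7}
$$
∎

**Lemma 2.3.** *Let $d=d(z,\zeta)\ge1$.*

*(a) If $c_1\le\lambda$ on $\mathbb H$, then $|\Lambda_1(z,\zeta)|\le C\lambda\,d\,e^{-d}$.*

*(b) If $m\ge2$ and $c_m(\xi)\le\lambda e^{(m-2)\min\{d(\xi,z),d(\xi,\zeta)\}}$ for all $\xi\in\mathbb H$, then $|\Lambda_m(z,\zeta)|\le C_m\lambda e^{-d}$.*

*Proof.* The integral in (2.7) equals
$$
(z-\zeta)^{-2m-1}\int_\zeta^z(\xi-\zeta)^m(z-\xi)^mF^{(2m+1)}(\xi)\,d\xi.
$$
Move the path to the geodesic, and let $\xi_\tau$ be its point at distance $\tau$ from $z$. By (2.4) and the inequality $2\sinh a\sinh b\le\sinh(a+b)$, we have $|\xi_\tau-z||\xi_\tau-\zeta|\le h(\xi_\tau)|z-\zeta|$. Hence
$$
|\Lambda_m(z,\zeta)|\le\frac{h(z)^mh(\zeta)^m}{|z-\zeta|^{m+1}}\int_0^dc_m(\xi_\tau)h(\xi_\tau)^{1-m}\,d\tau.\tag{2.8}
$$
For $d\ge1$, (2.4) gives $h(z)h(\zeta)|z-\zeta|^{-2}\lesssim e^{-d}$. This proves (a).

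For (b), let $h_-\le h_+$ be the heights of the two points. Along a geodesic, $1/h$ solves $y''=y$. Therefore
$$
\frac1{h(\xi_\tau)}=\frac{\sinh(d-\tau)}{h(z)\sinh d}+\frac{\sinh\tau}{h(\zeta)\sinh d}\le\frac{2e^{-\min(\tau,d-\tau)}}{h_-}.
$$
The integral in (2.8) is thus at most $C_m\lambda h_-^{1-m}$. Since $h_+\le|z-\bar\zeta|\lesssim|z-\zeta|$, assertion (b) follows. ∎

### 2.3. Local testing

The next lemma converts a finite family of tests into a lower bound for $a_k(f)$. Its Cauchy–Schwarz step is the one behind the sparse matrix estimate of [1, Lemma 3.1].

**Lemma 2.4.** *Let $u_1,\dots,u_M$ lie in the unit ball of $L^1(\mathbb R)$. Suppose that*
$$
|\mathcal B(u_i,u_i)|\ge\mu\quad\text{for all }i,\qquad\sum_{i\ne j}|\mathcal B(u_i,u_j)|^2\le M\mu^2/8.
$$
*Then $\mu\le4k\,a_k(f)$, where $k=\lceil M/2\rceil$.*

*Proof.* Let $T=(\mathcal B(u_i,u_j))$. We first show that $s_k(T)\le Ma_k(f)$. Move the mass in the two variables to two disjoint finite grids. By dominated convergence, it suffices to treat
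$$
T_{ij}=\sum_{x,y}L_f(x,y)u_i(x)v_j(y),
$$
where $u_i$ and $v_j$ have $\ell^1$ norm at most one on the respective grids.

Put $\bar u=M^{-1}\sum|u_i|$ and $\bar v=M^{-1}\sum|v_j|$, and discard the points where they vanish. The matrix $X=(\sqrt{\bar u(x)\bar v(y)})$ has rank one and norm at most one. We have $T=U^{\mathsf T}(L_f\circ X)V$, where $U_{xi}=u_i(x)/\sqrt{\bar u(x)}$ and $V$ is defined likewise. By Cauchy–Schwarz,
$$
\|Uc\|^2\le M\sum_x\sum_i|c_i|^2|u_i(x)|\le M\|c\|^2.
$$
The same bound holds for $V$, and so $s_k(T)\le Ma_k(f)$.

Let $E$ be the off-diagonal part of $T$. Since $M-k+1\ge M/2$, the hypothesis gives $s_{M-k+1}(E)\le\mu/2$. Thus $\mu\le s_M(T-E)\le s_k(T)+\mu/2$, and $\mu\le2Ma_k(f)\le4ka_k(f)$. ∎

## 3. Bumps and rational reconstruction

A *bump* on a bounded interval $I$ is a real $C^2$ function $\phi$ on $\mathbb R$, supported in $\bar I$, with $|\phi''|\le|I|^{-2}$. Then $|\phi'|\le|I|^{-1}$ and $|\phi|\le1$. Let $\|v\|_{\mathcal A}$ be the infimum of $\sum|c_k|$ over all expansions $v=\sum c_k\phi_k$ into bumps. This norm dominates the supremum norm and is invariant under translations and dilations.

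We need a Jackson inequality of Pekarskii's type [8] in which the approximant is the derivative of a rational function. We begin with a single bump.

**Lemma 3.1.** *For each $\eta>0$ there is $D_\eta$ such that every bump $\phi$ satisfies $\|\phi-r'\|_{\mathcal A}\le\eta$ for some real rational $r$ of degree at most $D_\eta$.*

*Proof.* We may take $I=[0,1]$. Let $0<\varepsilon\le1$. A smooth partition of unity at scale $\varepsilon$ shows that, for $v\in C^2$,
$$
|v^{(k)}(x)|\le\frac{\varepsilon^{2-k}}{1+x^2}\quad(k=0,1,2)\qquad\Longrightarrow\qquad\|v\|_{\mathcal A}\le C\varepsilon.\tag{3.1}
$$
Indeed, the piece near $j\varepsilon$ is $C\varepsilon^2(1+j^2\varepsilon^2)^{-1}$ times a bump. By (3.1) and the Arzelà–Ascoli theorem, the bumps on $[0,1]$ form a totally bounded subset of $\mathcal A$. So it suffices to approximate one fixed $\phi$, with no bound on the degree.

The function $\phi_L(x)=L^{-1}\phi(x/L)$ has norm at most $1/L$, and $\phi-\phi_L=\Psi'$ for some compactly supported $\Psi\in C^3$. Approximate $\Psi(\tan(\theta/2))$ in $C^3$ by real trigonometric polynomials. This yields rational functions $r$ for which $\sup_x(1+x^2)|(\Psi-r)^{(k)}(x)|$ is arbitrarily small for $k=1,2,3$. Take $L$ large and apply (3.1) with $\varepsilon=1$. ∎

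**Lemma 3.2.** *If $\|v\|_{\mathcal A}\le1$ and $n\ge1$, then $v=v_1+v_2$, where $\|v_1\|_\infty\le C/n$ and $v_2$ is a combination of at most $Cn$ bumps whose coefficients have $\ell^1$ norm at most $C$.*

*Proof.* By the one-third trick, each interval lies in an interval of comparable length from one of finitely many fixed dyadic lattices. Discard a tail of norm at most $1/n$ and split the rest into boundedly many parts. It then suffices to treat a finite sum $v=\sum c_I\phi_I$ over the dyadic subintervals of one interval $I_0$, with $c_I\ge0$ and $\sum c_I\le1$.

Pass from small intervals to large ones. Select $I$ when $\sum c_{I'}>1/n$, the sum being over those $I'\subset I$ that lie in no previously selected interval. Fewer than $n$ intervals are selected. Adjoin $I_0$, and then the smallest common dyadic ancestor of each pair. The resulting family $\mathcal S$ is closed under taking such ancestors and has at most $2n$ members.

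For $J\in\mathcal S\setminus\{I_0\}$, take the smallest member of $\mathcal S$ strictly containing $J$, and let $J^*$ be the half of it that contains $J$. Every member of $\mathcal S$ inside $J^*$ lies in $J$. Hence the sets $J^*\setminus J$ are pairwise disjoint. Put
$$
p_J=\sum_{J\subsetneq I\subset J^*}c_I\phi_I,\qquad p_{I_0}=0.
$$
If this sum is nonempty, then $J^*$ was not selected, so its coefficients add up to at most $1/n$.

Let $0\le\chi_J\le1$ be a standard cutoff, equal to one on $J$ and supported in $3J$. Then $\chi_Jp_J$ is $C/n$ times a bump. Thus $v_2=\sum_{J\in\mathcal S}(c_J\phi_J+\chi_Jp_J)$ has the required form, and
$$
v-v_2=\sum_{J\in\mathcal S}(1-\chi_J)p_J+{\sum}'c_I\phi_I,
$$
where $\sum'$ runs over the intervals containing no member of $\mathcal S$. The terms of the first sum are bounded by $1/n$ and vanish outside the disjoint sets $J^*\setminus J$. At a point $x$, the largest interval of $\sum'$ containing $x$ was not selected. So the second sum is also bounded by $1/n$. ∎

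**Proposition 3.3.** *For $v\in\mathcal A$ and $n\ge1$, there is a real rational $r$ with $\deg r\le Cn$ and $\|v-r'\|_\infty\le C\|v\|_{\mathcal A}/n$.*

*Proof.* Let $\|v\|_{\mathcal A}\le1$. Apply Lemma 3.2, and then Lemma 3.1 with a small absolute $\eta$ to each bump in $v_2$. This gives
$$
v=r_0'+v_1+\tilde v,\qquad\deg r_0\le Cn,\qquad\|v_1\|_\infty\le C/n,\qquad\|\tilde v\|_{\mathcal A}\le1/4.
$$
Repeat on $\tilde v$, using $\lceil2^{-k}n\rceil$ in place of $n$ at step $k$, for $k\le\log_2n$. The degrees add up to at most $Cn$. The uniform errors add up to at most $C\sum_k4^{-k}2^k/n$, and the last remainder has norm at most $1/n$. ∎

## 4. Necessary estimates

We now bound $\rho_n(f)$ by the numbers $a_k(f)$. Derivative tests control the oscillation of $G$ between nearby points, after a rational function is removed. Differences of two Poisson kernels then control its oscillation between distant points.

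### 4.1. Nearby points

**Proposition 4.1.** *Let $K,n\ge1$ be integers and $\lambda>0$, and suppose that*
$$
k\,a_k(f)\le\lambda(n/k)^K,\qquad1\le k\le n.\tag{4.1}
$$
*There is a real rational Lipschitz function $r$ with $\deg r\le C_Kn$ such that the holomorphic function $F_1$ associated with $f-r$ satisfies $h|F_1''|+h^2|F_1'''|\le C_K\lambda$.*

*Proof.* Constants in this proof depend only on $K$. Take $m=2K+2$ and write $c=c_m$. Call $z$ a *peak* if $c(\xi)\le2c(z)e^{2Kd(z,\xi)}$ for all $\xi$. If $c(z)>0$ and $z$ is not a peak, move to a point violating this inequality, and repeat. The process stops because $c$ is bounded by (2.5). So there is a peak $z'$ with
$$
c(z')\ge c(z)e^{2Kd(z,z')}.\tag{4.2}
$$

Consider $M$ peaks at mutual distances at least $R\ge1$, all with $\mu<c\le2\mu$. By Lemmas 2.2 and 2.3(b), the matrix $(\mathcal B(u_z,u_\zeta))$ has diagonal entries of modulus $\gtrsim\mu$ and off-diagonal entries $O(\mu e^{-d(z,\zeta)})$. The squares of the latter add up to at most $CM\mu^2e^{-R}$. Fix $R$ so large that Lemma 2.4 applies to the normalized tests. We obtain
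$$
\mu\le C_1k\,a_k(f),\qquad k=\lceil M/2\rceil.
$$

Put $\mu_j=2^{j+1}C_1\lambda$ for $j\ge0$. If $\mu=\mu_j$ and $M\le2n$, then (4.1) gives $(k/n)^K\le2^{-j-1}$. In particular $M=2n$ is impossible. Hence a maximal $R$-separated set $\mathcal Z_j$ of peaks with $\mu_j<c\le2\mu_j$ has at most $2n2^{-j/K}$ points.

Let $c(z)>\mu_0$. By (4.2), there is $j$ such that $c(z)\le2\mu_j$ and $z$ lies within distance $R+(j+1)(\log2)/(2K)$ of $\mathcal Z_j$. A hyperbolic disk of this radius is covered by $C2^{j/(2K)}$ Euclidean disks of the form $|\zeta-\zeta_0|\le h(\zeta_0)/2$. We can therefore partition $\{c>\mu_0\}$ into finitely many Borel sets $Q$, with points $\zeta_Q$ and integers $j_Q\ge0$, such that
$$
|\zeta-\zeta_Q|\le\tfrac12h(\zeta_Q)\quad\text{and}\quad c(\zeta)\le C2^{j_Q}\lambda\quad\text{on }Q,\qquad\sum_Q(1+j_Q)\le Cn.\tag{4.3}
$$

The weighted Bergman reproducing formula gives, with a constant $\gamma_m$,
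$$
F^{(2m+1)}(z)=\gamma_m\int_{\mathbb H}\frac{F^{(2m+1)}(\zeta)h(\zeta)^{2m}}{(z-\bar\zeta)^{2m+2}}\,dA(\zeta).\tag{4.4}
$$
To justify this, apply the formula to $F^{(2m+1)}(\zeta+i\varepsilon)(1-i\varepsilon\zeta)^{-2m-2}$ and use dominated convergence, which (2.5) permits.

For $\zeta\in Q$, expand $(z-\bar\zeta)^{-2m-2}$ in powers of $(\bar\zeta-\bar\zeta_Q)/(z-\bar\zeta_Q)$. This ratio has modulus at most $1/2$. Keeping the powers up to $2j_Q$ leaves an error of at most $C2^{-j_Q}|z-\bar\zeta|^{-2m-2}$.

Insert these truncations in (4.4) and omit the region $\{c\le\mu_0\}$. The result $S$ is a linear combination of the functions $(z-\bar\zeta_Q)^{-k}$ with $2m+2\le k\le2m+2+2j_Q$. By (4.3),
$$
|F^{(2m+1)}(z)-S(z)|\le C\lambda\int_{\mathbb H}\frac{dA(\zeta)}{|z-\bar\zeta|^{2m+2}}\le C\lambda h(z)^{-2m}.\tag{4.5}
$$

We have $S=S_0^{(2m+1)}$ for a rational function $S_0$ of degree at most $Cn$ that vanishes at infinity and has its poles in the lower half-plane. Take $r=\operatorname{Re}S_0$ on $\mathbb R$, so that $F_1=F-S_0$. By (2.5), the derivatives of $F_1$ of order at least two vanish at $i\infty$. Repeated vertical integration of (4.5) gives the assertion. ∎

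### 4.2. Vertical edges

**Proposition 4.2.** *Suppose that $h|F''|+h^2|F'''|\le\lambda$ on $\mathbb H$ and $na_n(f)\le\lambda$. Then $\rho_{Cn}(f)\le C\lambda$ for an absolute integer $C$.*

*Proof.* The function $G$ is $\lambda$-Lipschitz for the metric $d$. An *edge* is a compact vertical segment in $\mathbb H$. An edge with top $z$ and bottom $z'$ is *heavy* if $|G(z)-G(z')|>C_2\lambda$.

*Step 1: for large $C_2$, there are no $2n$ heavy edges at mutual distances at least $1$.* Suppose there are. Attach to each edge $\gamma$ the test $u_\gamma=(P_z-P_{z'})/2$. Since $d(sz+(1-s)z',z)\le\log(1/s)$, formula (2.6) gives $|\mathcal B(P_z,P_{z'})-G(z)|\le\lambda$. Therefore
$$
4|\mathcal B(u_\gamma,u_\gamma)|\ge(C_2-2)\lambda.
$$

Let $\gamma$ have top $x+ib$. Let $\gamma'$ be another of these edges, with bottom $x'+ia$ and top at height at least $b$. Put $\ell=|x-x'|$. The point $x'+i\max(a,b)$ lies on $\gamma'$, and separation gives $\ell+a\ge b$.

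By (2.6), $4\mathcal B(u_\gamma,u_{\gamma'})$ is the real part of the integral of $\partial_z\partial_\zeta L_F$ over $\gamma\times\gamma'$. Lemma 2.3(a), the bound $de^{-d}\lesssim e^{-3d/4}$ and (2.4) give
$$
|\mathcal B(u_\gamma,u_{\gamma'})|\le C\lambda\int_0^b\int_a^\infty\Big(\frac{ss'}{\ell^2+s'^2}\Big)^{3/4}\frac{ds'}{s'}\frac{ds}s\le C\lambda\Big(\frac b{\ell+a}\Big)^{3/4}.
$$
For the edges $\gamma'$ with $\ell+a\le2^kb$, the points $x'+i\max(a,b)$ are $1$-separated and lie in $[x-2^kb,x+2^kb]\times[b,2^kb]$. There are at most $C2^k$ of them. Since $\sum_k2^k2^{-3k/2}<\infty$, the squares of all off-diagonal entries add up to at most $Cn\lambda^2$, with $C$ independent of $C_2$. For large $C_2$, Lemma 2.4 applies and gives $(C_2-2)\lambda\le16na_n(f)\le16\lambda$, a contradiction.

*Step 2: few points control all heavy edges.* Fix $\varepsilon>0$ and consider only edges in $\{h\ge\varepsilon\}$. Choose heavy edges successively. At each stage, the candidates are the heavy edges at distance at least $1$ from those already chosen. Take a candidate whose top height is at most twice the infimum over all candidates. By Step 1, the process stops after $J<2n$ choices. Denote the tops by $z_j=x_j+ih_j$.

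Let $\gamma$ be any heavy edge, and let $j$ index the first chosen edge at distance less than $1$ from it. Then $\gamma$ was a candidate at stage $j$, so it reaches height $h_j/2$. It also contains a point $x+is$ with $|x-x_j|\le2h_j$ and $s\le3h_j$. Hence $\gamma$ meets the box
$$
[x_j-2h_j,x_j+2h_j]\times[h_j/2,3h_j].
$$

Now let $\varepsilon\le s<s'$, and suppose that no $j$ satisfies both $|x-x_j|\le2h_j$ and $s<h_j<s'$. If $s'>16s$, the edge from $x+4is$ to $x+is'/4$ meets no box and is not heavy. In all cases, the Lipschitz bound for $G$ yields
$$
|G(x+is)-G(x+is')|\le C\lambda.\tag{4.6}
$$

*Step 3: reconstruction.* Relabel so that $h_1\ge\dots\ge h_J$, and put $h_0=\infty$ and $h_{J+1}=\varepsilon$. Fix a smooth $0\le\chi\le1$, equal to one on $[-2,2]$ and supported in $[-3,3]$. Let $\chi_j(x)=\chi((x-x_j)/h_j)$. Let the constant $v_0$ be the limit of $G(is)$ along some sequence $s\to\infty$. For every $x$, it is also the limit of $G(x+is)$ along that sequence. Define
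$$
v_j=v_{j-1}+\chi_j\,(G(z_j)-v_{j-1}),\qquad1\le j\le J.
$$
We claim that
$$
|v_j(x)-G(x+ih_{j+1})|\le C\lambda,\qquad0\le j\le J.\tag{4.7}
$$
Let $k\le j$ be the last index with $|x-x_k|\le2h_k$, and let $k=0$ if there is none. By (4.6), $G(x+is)$ varies by at most $C\lambda$ for $s$ between $h_{j+1}$ and $h_k$. The number $v_j(x)$ is a convex combination of values $G(z_l)$ with $k\le l\le j$ and $|x-x_l|\le3h_l$, together with $v_0$ if $k=0$. Each such $G(z_l)$ is within $3\lambda$ of $G(x+ih_l)$. This proves (4.7).

It follows that $|G(z_j)-v_{j-1}|\le C\lambda$ on $\operatorname{supp}\chi_j$. Differentiating the recursion gives
$$
|v_j'|\le|v_{j-1}'|+C\lambda h_j^{-1}\mathbf 1_{\operatorname{supp}\chi_j}.
$$
The points $z_j$ are $1$-separated. So each $x$ lies in boundedly many of these supports with $h_j$ in a given dyadic range, and summation gives $|v_j'|\le C\lambda/h_j$. A second differentiation gives
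$$
|v_j''|\le|v_{j-1}''|+C\lambda h_j^{-2}\mathbf 1_{\operatorname{supp}\chi_j},
$$
whence $|v_j''|\le C\lambda/h_j^2$. Thus each $v_j-v_{j-1}$ is $C\lambda$ times a bump, and $\|v_J-v_0\|_{\mathcal A}\le Cn\lambda$.

Apply Proposition 3.3 to $v_J-v_0$ and add a linear function. By (4.7), we obtain a real rational $r_\varepsilon$ with
$$
\deg r_\varepsilon\le Cn,\qquad r_\varepsilon(0)=0,\qquad\sup_x|G(x+i\varepsilon)-r_\varepsilon'(x)|\le C\lambda.
$$
These functions are uniformly Lipschitz, so they converge locally uniformly to some $r$ along a sequence $\varepsilon\to0$. Normalize the joint coefficient vector of numerator and denominator and pass to a further subsequence. This shows that $r$ is rational of degree at most $Cn$. Since $G(\cdot+i\varepsilon)\to f'$ boundedly almost everywhere, $\|f-r\|_{\rm Lip}\le C\lambda$. ∎

The two propositions combine into the estimate that we need.

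**Proposition 4.3.** *For all integers $K,n\ge1$,*
$$
\sigma_n\le C_K\max_{k\le n}(k/n)^Ka_k(f).
$$

*Proof.* Put $A_n=\max_{k\le n}(k/n)^{K+1}a_k(f)$. Then (4.1) holds with $\lambda=nA_n$. Take $r$ from Proposition 4.1 and let $n'=n+\deg r$. By (2.2), $n'a_{n'}(f-r)\le C_K\lambda$. Proposition 4.2, applied to $f-r$ and $n'$, gives $\rho_{Dn}(f)\le DnA_n$ for an integer $D$ depending only on $K$.

For $n\ge D$, use this at $\lfloor n/D\rfloor$ and note that $A_{\lfloor n/D\rfloor}\le(2D)^{K+1}A_n$. For $n<D$, use $\sigma_n\le a_1(f)\le D^{K+1}A_n$. In both cases $\sigma_n\le C_KA_n$. ∎

## 5. Low-rank estimates and sufficiency

For the upper bound, different parts of $X$ require different rational approximants of $f$. The remainders lie in $S_{1,\infty}$, and adding them directly would lose a logarithm. We avoid the loss by conjugating them with independent random Blaschke products. This changes them by matrices of controlled rank and makes their Hilbert–Schmidt parts almost orthogonal.

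The first tool is a matrix version of partial balayage, whose trace norm bound follows the $L^1$ argument of Brezis and Strauss [3]. The idea of using an obstacle problem in place of the Calderón–Zygmund decomposition is not ours; we recall it from work of Ouyang, Spector and Stockdale on Riesz transforms.

**Lemma 5.1.** *For every matrix $X$ and $\lambda>0$, one can write $X=Y+(x-y)^2\circ U$ with*
$$
\|Y\|\le\lambda,\qquad\|Y\|_{S_1}\le\|X\|_{S_1},\qquad\operatorname{rank}U\le\|X\|_{S_1}/\lambda.
$$

*Proof.* Write $\mathcal DU=(x-y)^2\circ U$ and $\langle X,U\rangle=\operatorname{Re}\operatorname{Tr}(X^*U)$. Since $x_i\ne y_j$, the convex functional
$$
\tfrac12\langle\mathcal DU,U\rangle-\langle X,U\rangle+\lambda\|U\|_{S_1}
$$
has a minimizer $U$. For $Y=X-\mathcal DU$, the optimality condition says that $\|Y\|\le\lambda$ and $\langle Y,U\rangle=\lambda\|U\|_{S_1}$.

Let $U=\sum_k\tau_k\xi_k\eta_k^*$ be a singular value decomposition with all $\tau_k>0$. The two conditions force $Y\eta_k=\lambda\xi_k$ and $Y^*\xi_k=\lambda\eta_k$. Hence $\lambda\operatorname{rank}U\le\|Y\|_{S_1}$. Moreover, the partial isometry $V$ in the polar decomposition of $Y$ satisfies $\langle V,U\rangle=\|U\|_{S_1}$.

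For $s>0$, the kernel $e^{-s(x-y)^2}$ is an average of the kernels $e^{i\theta x}e^{-i\theta y}$, so it does not increase the trace norm. Thus $\langle V,e^{-s\mathcal D}U\rangle\le\langle V,U\rangle$. Differentiation at $s=0$ gives $\langle V,\mathcal DU\rangle\ge0$. Consequently $\|Y\|_{S_1}=\langle V,Y\rangle\le\langle V,X\rangle\le\|X\|_{S_1}$. ∎

For $z\in\mathbb H$, let $b_z(x)=(x-z)/(x-\bar z)$. For a finite multiset $Z\subset\mathbb H$ and real $x,y$, put
$$
\delta_Z(x,y)=\sum_{z\in Z}|b_z(x)-b_z(y)|=\sum_{z\in Z}\frac{2h(z)|x-y|}{|x-z||y-z|}.
$$

**Lemma 5.2.** *Let $r$ be a real rational Lipschitz function, and let $Z$ list its poles in $\mathbb H$ with multiplicity. Then*
$$
|L_r(x,y)-r'(x)|\le C\|r\|_{\rm Lip}\min\{1,\delta_Z(x,y)\}.
$$

*Proof.* Let $\|r\|_{\rm Lip}=1$. The rational function $R=L_r(x,\cdot)$ is bounded by one on $\mathbb R\cup\{\infty\}$ and has its poles in $Z\cup\bar Z$. We must estimate $|R(x)-R(y)|$, and may assume that $\delta=\delta_Z(x,y)\le3/4$. This problem is invariant under automorphisms of $\mathbb H$. So we move the two points to $0$ and $\infty$, and then $\delta=\sum2h(z)/|z|$.

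Let $\Theta=\prod_{z\in Z}b_z$. For $s>0$,
$$
1-|\Theta(is)|^2\le\sum_{z\in Z}(1-|b_z(is)|^2)\le\sum_{z\in Z}\frac{4s\,h(z)}{s^2+|z|^2}\le\delta.\tag{5.1}
$$
In particular $|\Theta(is)|\ge1/2$. Put $u=\Theta/\Theta(is)$. The function $R\,(2u-u^2)$ is bounded and holomorphic in $\mathbb H$, and $R\,(2u^{-1}-u^{-2})$ is bounded and holomorphic in the lower half-plane. Cauchy's formula gives
$$
R'(is)=\frac1{2\pi i}\int_{\mathbb R}\frac{R(\xi)\big[(1-u(\xi)^{-1})^2-(1-u(\xi))^2\big]}{(\xi-is)^2}\,d\xi.
$$
The bracket has modulus at most $5|\Theta(\xi)-\Theta(is)|^2$. The Poisson integral of $|\Theta-\Theta(is)|^2$ at $is$ equals $1-|\Theta(is)|^2$. Hence $|R'(is)|\le\frac5{2s}(1-|\Theta(is)|^2)$. Integrating over $s>0$ with the middle bound in (5.1) gives $|R(0)-R(\infty)|\le5\pi\delta/2$. ∎

**Lemma 5.3.** *For every finite multiset $Z\subset\mathbb H$ there is a set $W\subset\mathbb H$ with $\#W\le\#Z$ and the following property. If $\delta_Z(x,y)>12\pi$, then $|b_\zeta(x)-b_\zeta(y)|\ge1/5$ for some $\zeta\in W$.*

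*Proof.* We may assume $Z\ne\emptyset$. The density $\sum_{z\in Z}|b_z'|$ has total mass $2\pi\#Z$. Divide $\mathbb R$ into $\#Z$ intervals of mass $2\pi$. For each bounded one, $I$, put into $W$ the point at height $|I|$ above its center.

Let $\ell=y-x>0$. Suppose that $x$ or $y$ lies in an interval $I$ with $|I|\le2\ell$. The corresponding point $\zeta$ is within $2|I|$ of one of $x,y$ and within $5\ell$ of the other. So $|b_\zeta(x)-b_\zeta(y)|\ge1/5$.

Otherwise both points lie in intervals longer than $2\ell$. If these intervals coincide, then $\delta_Z(x,y)\le2\pi$. If they differ, their union contains $E=[x-\ell,x]\cup[y,y+\ell]$. For $z\in Z$ with $|x-z|\le|y-z|$, we have $|x-z|+\ell\le3|y-z|$, and hence
$$
\int_E|b_z'|\ge\int_0^\ell\frac{2h(z)\,ds}{(s+|x-z|)^2}=\frac{2h(z)\ell}{|x-z|(|x-z|+\ell)}\ge\frac13|b_z(x)-b_z(y)|.
$$
The other points of $Z$ are treated symmetrically. Summation gives $\delta_Z(x,y)\le12\pi$. ∎

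We can now prove the main upper estimate.

**Proposition 5.4.** *Let $t>0$, and let $X$ be a matrix whose nonzero singular values $s_k$ all exceed $t/\|f\|_{\rm Lip}$. Then, with an absolute constant $C$,*
$$
N(2t;L_f\circ X)\le CM,\qquad M=\#\{(m,k):\sigma_ms_k>t\}.
$$

*Proof.* Assume $X\ne0$ and put $\tilde\rho_n=\rho_n(f)+t/\|X\|$.

*Step 1: levels.* Set $n_0=1$ and $\varepsilon_j=\tilde\rho_{n_j}$. Let $n_{j+1}$ be the least $n\ge2n_j$ with $\tilde\rho_n\le\varepsilon_j/2$, as long as one exists. Since $\tilde\rho$ is bounded below, the construction ends at some index $J$.

For every $m\ge1$ there is a level $j$ with $n_j\le2m$ and $\varepsilon_j\le2\tilde\rho_m$. Indeed, take the last $j$ with $n_j\le m$. If $\varepsilon_j>2\tilde\rho_m$, then $m<n_{j+1}\le2m$, and $j+1$ works.

Let $\nu_k=\#\{m:\sigma_ms_k>t\}$. Then $\nu_k\ge1$ and $\sum\nu_k=M$. Since $\sigma_{\nu_k+1}s_k\le t$, we have $\tilde\rho_{\nu_k+1}s_k\le3\nu_kt$. Assign the $k$th term of the singular value decomposition of $X$ to a level that corresponds to $m=\nu_k+1$. This gives $X=\sum_jX_j$ and $M=\sum_jM_j$ with
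$$
n_j\operatorname{rank}X_j\le4M_j,\qquad\varepsilon_j\|X_j\|_{S_1}\le6tM_j.\tag{5.2}
$$
By Lemma 5.1 with $\lambda=t/\varepsilon_j$, we can write $X_j=Y_j+(x-y)^2\circ U_j$, where
$$
\operatorname{rank}U_j\le6M_j,\qquad\|\varepsilon_jY_j\|_{S_1}\le6tM_j,\qquad\|\varepsilon_jY_j\|_{S_2}^2\le6t^2M_j.\tag{5.3}
$$

Choose real rational functions $r_j$ with $\deg r_j<n_j$ such that $g_j=f-r_j$ has $\|g_j\|_{\rm Lip}\le\varepsilon_j$. Put $q_j=(r_J-r_j)'$, and define $\Gamma_j$ by
$$
L_{g_j}(x,y)=q_j(x)+\varepsilon_j\Gamma_j(x,y).
$$
Then $|q_j|\le2\varepsilon_j$ and $|\Gamma_j|\le3$.

*Step 2: random phases.* For $l<J$, let $Z_l$ list the poles of $r_{l+1}-r_l$ in $\mathbb H$, so that $\#Z_l\le n_{l+1}$. Write $\delta_l=\delta_{Z_l}$, and set $\delta_J=\infty$. We have $g_j=g_J+\sum_{l=j}^{J-1}(r_{l+1}-r_l)$ and $\varepsilon_l\le2^{j-l}\varepsilon_j$ for $l\ge j$. Lemma 5.2 therefore gives
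$$
|\Gamma_j|\le C\sum_{l=j}^J2^{j-l}\min(1,\delta_l).\tag{5.4}
$$

For $1\le l\le J$, let $W_l$ be the set given by Lemma 5.3 for the concatenation of $Z_0,\dots,Z_{l-1}$. Thus $\#W_l\le2n_l$. Define
$$
\Theta_j=\prod_{l=1}^j\prod_{\zeta\in W_l}b_\zeta^{\,\theta(j,l,\zeta)},\qquad T_j(x,y)=\Theta_j(x)\overline{\Theta_j(y)},
$$
where all exponents are independent and uniformly distributed on $\{0,1\}$. The kernels $T_0,\dots,T_J$ are independent and unimodular, and $\deg\Theta_j\le4n_j$. We claim that, pointwise,
$$
\sum_{j=0}^J|\Gamma_j|^2\,|\mathbb ET_j|^2\le C.\tag{5.5}
$$

Fix $(x,y)$, and let $l_0$ be the first index with $\delta_0+\dots+\delta_{l_0}>12\pi$. By (5.4),
$$
\sum_{j\le l_0}|\Gamma_j|\le C\sum_{l<l_0}\delta_l+C\sum_{j\le l_0\le l}2^{j-l}\le C.
$$
For $j>l_0$, Lemma 5.3 applies to each $W_l$ with $l_0<l\le j$. Hence
$$
|\mathbb ET_j|^2=\prod_{l=1}^j\prod_{\zeta\in W_l}\Big(1-\tfrac14|b_\zeta(x)-b_\zeta(y)|^2\Big)\le(0.99)^{j-l_0}.
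$$
Together with $|\Gamma_j|\le3$, these two bounds prove (5.5).

*Step 3: decomposition.* For every value of the exponents,
$$
L_f\circ X_j=L_{r_j}\circ X_j+\big[(1-T_j)L_{g_j}\big]\circ X_j+\big[T_j\,(x-y)^2L_{g_j}\big]\circ U_j+\big[T_jL_{g_j}\big]\circ Y_j.
$$
The first kernel on the right has rank less than $n_j$. The second equals
$$
-\overline{\Theta_j(y)}\,L_{\Theta_j}(x,y)\,(g_j(x)-g_j(y))
$$
and has rank at most $8n_j$. The third equals $T_j\,(x-y)(g_j(x)-g_j(y))$ and has rank at most $4$. By (5.2) and (5.3), the first three terms have total rank at most $60M_j$. So $L_f\circ X=E_0+E_1+E_2$, where $\operatorname{rank}E_0\le60M$ and
$$
E_1=\sum_j[T_j\,q_j(x)]\circ Y_j,\qquad E_2=\sum_j[T_j\Gamma_j]\circ\varepsilon_jY_j.
$$

Each term of $E_1$ is $Y_j$ multiplied on both sides by diagonal matrices. Hence $\|E_1\|_{S_1}\le12tM$ by (5.3). For each entry of $E_2$, independence, Cauchy–Schwarz and (5.5) give
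$$
\mathbb E\Big|\sum_jT_j\Gamma_j\varepsilon_jY_j\Big|^2\le\Big|\sum_j(\mathbb ET_j)\Gamma_j\varepsilon_jY_j\Big|^2+\sum_j|\Gamma_j\varepsilon_jY_j|^2\le C\sum_j|\varepsilon_jY_j|^2.
$$
Sum over the entries and use (5.3). For some choice of the exponents, $\|E_2\|_{S_2}^2\le Ct^2M$. For this choice,
$$
N(2t;L_f\circ X)\le\operatorname{rank}E_0+t^{-1}\|E_1\|_{S_1}+t^{-2}\|E_2\|_{S_2}^2\le CM.
$$
∎

The main theorems now follow.

*Proof of Theorem 1.2.* By Lemma 2.1, we may work with $\omega_n=\omega_n(f,w)$. Normalize $\|f\|_{\rm Lip}=1$.

For the lower bound, write $a=(a_m(f))$ and let $0<t<(a\otimes w)_n$. There is a finite set of indices $k$, with integers $m_k\ge1$, such that $w_ka_{m_k}>t$ and $\sum m_k\ge n$. Choose rank-one contractions $X_k$ with $w_ks_{m_k}(L_f\circ X_k)>t$. After a small change of labels, no row label of one block equals a column label of another. The matrix $X=\bigoplus_kw_kX_k$ then satisfies $\|X\|_w\le1$ and $s_n(L_f\circ X)>t$. Thus $\omega_n\ge(a\otimes w)_n$.

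Next fix an integer $K\ge2\beta$, and let $C_K$ be the constant in Proposition 4.3. If $\sigma_n>C_Kt$, there are $l\ge0$ and $k>2^{-l-1}n$ with $a_k>2^{lK}t$. Hence
$$
N(C_Kt;\sigma)\le\sum_{l\ge0}2^{l+1}N(2^{lK}t;a).
$$
Replace $t$ by $t/w_k$ and sum over $k$. Using (2.1) with $j=4^l$, we get
$$
N(C_Kt;\sigma\otimes w)\le\sum_{l\ge0}2^{l+1}N(2^{lK}t;a\otimes w)\le4N(\kappa t;a\otimes w).
$$
One more application of (2.1) absorbs the factor $4$. Therefore $(\sigma\otimes w)_n\lesssim(a\otimes w)_n\le\omega_n$.

For the upper bound, fix $q>\max(1,1/\alpha)$. By (1.2), $\sum_{k\ge n}w_k^q\le Cnw_n^q$. Let $\|X\|_w\le1$ and $t=(\sigma\otimes w)_n$. Then $t\ge w_n$ and $N(t;\sigma\otimes w)<n$.

Write $X=X'+X''$, where $X'$ collects the singular values exceeding $t$. Proposition 5.4 gives $N(2t;L_f\circ X')\le Cn$. Also
$$
\|X''\|_{S_q}^q\le nt^q+\sum_{k>n}w_k^q\le Cnt^q,
$$
so (2.3) gives $N(t;L_f\circ X'')\le Cn$. Hence $\omega_{Dn}\le3(\sigma\otimes w)_n$ for an integer $D$ depending only on the constants in (1.2). By (2.1), $\omega_n\lesssim(\sigma\otimes w)_n$ for $n\ge D$. For $n<D$, (2.3) and (2.1) give $\omega_n\le C_q\|w\|_{\ell^q}\lesssim w_1\lesssim(\sigma\otimes w)_n$.

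Finally, the best constant in (1.1) for $\mathcal I_w$ is $\sup_n\Omega_n(f,w)/w_n$. ∎

*Proof of Theorem 1.1.* Let $w_k=k^{-1/p}$ and $\Sigma_n=\sum_{m\le n}\sigma_m^p$. We have
$$
N(t;\sigma\otimes w)=\sum_m\#\{k\ge1:k<(\sigma_m/t)^p\}.
$$
If $t^p=\Sigma_n/n$, then $t\ge\sigma_n$. Only the indices $m<n$ contribute, and the sum is less than $n$. If $t^p=\Sigma_n/(2n)$, the sum is at least $\sum_{m\le n}((\sigma_m/t)^p-1)=n$. Thus
$$
\tfrac12\Sigma_n\le n(\sigma\otimes w)_n^p\le\Sigma_n.
$$
Theorem 1.2 now gives (1.3), and taking the supremum over $n$ gives the characterization. ∎

We close with two consequences for the weak trace class. Suppose that $f$ has compact support and $f'$ has modulus of continuity $\psi$. Jackson's theorem, applied to $f(\tan(\theta/2))$, gives $\rho_n(f)=O(\psi(1/n)+1/n)$. So $f$ is $S_{1,\infty}$-Lipschitz whenever $f'$ satisfies the Dini condition.

On the other hand, Peller's condition does not suffice, even with compact support. Let $\chi$ be smooth, compactly supported and equal to one near $[0,\pi]$, and put
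$$
f(x)=\chi(x)\sum_{k\ge1}k^{-2}3^{-k}\sin(3^kx).
$$
Then $f\in B^1_{\infty,1}$, so $f$ is $S_1$-Lipschitz by [9]. At the points $l\pi3^{-j}$, $0\le l\le3^j$, the terms of $f'$ with $k\ge j$ add up to $(-1)^l\sum_{k\ge j}k^{-2}$. The remaining terms change by $O(j^{-2})$ between consecutive points.

For large $j$, if $\|f-r\|_{\rm Lip}<1/(2j)$, then the increments of $r'$ between these points alternate in sign. So $r''$ has at least $3^j-1$ zeros, while $\deg r''\le3\deg r$. It follows that $\rho_n(f)\gtrsim1/\log(n+1)$. By Theorem 1.1, $f$ is not $S_{1,\infty}$-Lipschitz.
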